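# Gradient blow-up at bounded density for the Chaplygin gas: a counterexample to Majda's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Majda conjectured that an $H^s$ solution, $s>d/2+1$, of a totally linearly degenerate symmetrizable system of conservation laws can break down only by leaving every compact subset of the state space. We disprove this for its prototype, the isentropic Chaplygin gas, in every dimension $d\ge2$ and for every $s>d/2+1$. Our solutions are radial, irrotational and uniformly subsonic, with density bounded above and below. Their gradient blows up at a single point. We also give a counterexample with $C^\infty$ data for a strictly hyperbolic $3\times3$ system in one dimension.

## 1. Introduction

The isentropic Chaplygin gas in $\mathbb R^d$ is governed by
$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad (\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla\Big(P_0-\frac1\rho\Big)=0. \tag{1.1}
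$$
In terms of the sound speed $c=1/\rho$, this is the symmetric hyperbolic system
$$
c_t+u\cdot\nabla c=c\operatorname{div}u,\qquad u_t+u\cdot\nabla u=c\nabla c. \tag{1.2}
$$
All its characteristic fields are linearly degenerate. It is the standard test case for the following conjecture [M, p. 89]; see also the formulations in [DXY, §1.1] and [JKW, Remark 1.7].

> **Majda's conjecture.** For a totally linearly degenerate symmetrizable system of conservation laws, a solution with data in $H^s_{ul}(\mathbb R^d)$, $s>d/2+1$, exists globally unless it leaves every compact subset of the state space in finite time.

For (1.1), this says that the gradient cannot blow up while $\rho$, $1/\rho$ and $u$ stay bounded.

### Previous results

Global existence for (1.1) is known for small irrotational data, by Christodoulou [C1] and Klainerman [Kl] for $d=3$ and by Alinhac [A] for $d=2$. Gao and Yin [GY] recently treated weakly decaying data for $d=3$. Godin [G] treated small spherically symmetric data with variable entropy. Ding, Xin and Yin [DXY] verified the conjecture for two-dimensional irrotational short pulse data, whose derivatives are large.

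In one dimension, gradient blow-up of bounded solutions is excluded for strictly hyperbolic, linearly degenerate $2\times2$ systems [RS]. For larger systems it is excluded for data of small total variation [B]. See [L] for a survey.

In the known breakdown results for the Chaplygin gas and related models, the solution leaves the state space, through concentration or loss of hyperbolicity [NS, KWZ, CL]. Bahouri, Marachli and Perelman [BMP] constructed curvature blow-up, at arbitrarily high finite regularity, for timelike minimal hypersurfaces in $\mathbb R^{1+8}$ near the Simons cone. Those hypersurfaces are not graphs over a hyperplane and do not give solutions of (1.1). To my knowledge, no counterexample to the conjecture was known for (1.1), for any $d$ or $s$.

### New results

**Theorem 1.** *Let $d\ge2$ and $s>d/2+1$. There are $T>0$, $K>1$ and a radial, hence irrotational, solution of (1.1) with*
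$$(\rho-1,u)\in C([0,T);H^s(\mathbb R^d))\cap C^1([0,T);H^{s-1}(\mathbb R^d)),$$
*equal to $(1,0)$ outside a fixed ball, with the following properties.*

1. *On $[0,T)\times\mathbb R^d$ we have $K^{-1}\le\rho\le K$ and $|u|\le(1-K^{-1})c$.*
2. *For $0\le t<T$,*
$$\frac{1}{K(T-t)}\le\|\nabla(\rho,u)(t)\|_{L^\infty}\le\frac K{T-t}.$$
3. *The solution is $C^1$ up to time $T$ away from $x=0$. The central density $\rho(t,0)$ is a nonconstant periodic function of $\log(T-t)$.*

So the conjecture fails at every Sobolev index, already for the equation studied in [DXY]. For general systems it also fails for $C^\infty$ data, even in one dimension.

**Theorem 2.** *There are an open set $\mathcal G\subset\mathbb R^3$ and a real-analytic $f:\mathcal G\to\mathbb R^3$, with $Df$ having the constant eigenvalues $-1,0,1$, such that the following holds. The system $U_t+f(U)_x=0$ has a $C^\infty$ solution on $[0,T)\times\mathbb R$ that is constant outside a bounded interval, takes values in a compact subset of $\mathcal G$, and satisfies $|U_x(t,0)|\ge1/(T-t)$.*

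**Scope.** The data in Theorem 1 are not small, and they and $K$ depend on $s$. We do not decide whether (1.1) has such a singularity from $C^\infty$ data. We do not address the small-data problem with vorticity emphasized in [GY], and we do not claim that the blow-up is stable.

Theorem 1 does rule out the natural a priori estimate for smooth solutions. Mollifying its data gives $C^\infty$ solutions that have data bounded in $H^s$ and reach arbitrarily large gradients before time $T$, while their values stay in one compact set of states.

### Idea of the proof

For subsonic radial flows we use the radius as the evolution variable. The system then has a maximum principle. We make the central density oscillate periodically in $\log(T-t)$ and solve outward, so boundedness and blow-up are built in.

The difficulty is to show that the resulting Cauchy data are regular. For the linear wave equation, this construction produces a singularity along the whole backward cone. Here the outgoing wave compresses the incoming characteristics. Going backward in time it therefore stretches the incoming wave, and this gains derivatives.

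The gain becomes arbitrarily large if the Mach number on the cone stays just below $1/\sqrt d$ most of the time. We arrange this by alternating long phases of compression and expansion (Section 3). A monotonicity formula (Lemma 2.3) transfers the gain to all characteristics outside the cone (Section 4).

A gain of regularity from a blue shift also occurs in Christodoulou's naked singularities [C2]. Self-similar solutions of the related radial membrane equation were studied by Eggers and Hoppe [EH]. The proof of Theorem 2 borrows Tao's idea [T] of choosing the solution first and the nonlinearity afterwards.

We use two standard tools. The first is the Cauchy–Kovalevskaya theorem. The second is the local theory of symmetrizable hyperbolic systems [Ka; M, Ch. 2]. It gives existence and uniqueness on a time interval controlled by the Sobolev norm and the range of the data. It also gives finite propagation speed, continuous dependence on data and coefficients, and continuation as long as the solution stays in a compact set of states with bounded gradient.

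## 2. The radial system

Put
$$m=\frac{d-1}2,\qquad k=m+1,\qquad\text{so that } k^2-m^2=d.$$
Let $r=|x|$ and $u=v(t,r)\,x/r$, with $|v|<c$. System (1.2) becomes
$$
(\partial_t-(c-v)\partial_r)(c+v)=\frac{2mcv}r,\qquad(\partial_t+(c+v)\partial_r)(c-v)=\frac{2mcv}r .
$$
Define
$$
a=\log(c+v),\quad b=\log(c-v),\quad\psi=a-b,\quad S=m\sinh\psi,\quad C=m\cosh\psi,
$$
$$
\lambda=\log r,\qquad D_+=r(\partial_r+e^{-a}\partial_t),\qquad D_-=r(\partial_r-e^{-b}\partial_t).
$$
Then $D_\pm\lambda=1$, and the system is
$$
D_-a=-S,\qquad D_+b=S. \tag{2.1}
$$
The fields $D_\pm$ and the system are invariant under dilations of $(t,r)$. Any bounded solution of (2.1) describes a uniformly subsonic flow with density bounded above and below.

We call the integral curves of $D_+$ *out-rays* and those of $D_-$ *in-rays*. Both are oriented by **increasing $r$**, so in-rays run backward in time. The *length* of a ray segment means the increment $\Delta\lambda$ along it.

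We have $[D_-,D_+]\lambda=0$ and $[D_-,D_+]t=re^{-a}(1+S)+re^{-b}(1-S)$. Since $S\tanh(\psi/2)=C-m$, it follows that
$$
[D_-,D_+]=(k-C)(D_+-D_-). \tag{2.2}
$$

**Lemma 2.1.** *For a smooth solution put $p_j=D_+^ja$ and $q_j=D_-^jb$. For $j\ge1$,*
$$
\begin{aligned}
D_-p_j&=\big(j(k-C)-C\big)p_j+F_j(\psi,p_1,\dots,p_{j-1}),\\
D_+q_j&=\big(j(k-C)-C\big)q_j+G_j(\psi,q_1,\dots,q_{j-1}),
\end{aligned} \tag{2.3}
$$
*where $F_j,G_j$ are smooth, $F_1=kS$ and $G_1=-kS$. Every derivative of $(a,b)$ of order $j$ with respect to $r\partial_t$ and $r\partial_r$ is a smooth function of $a,b,p_1,q_1,\dots,p_j,q_j$.*

*Proof.* Note that $D_+\psi=p_1-S$ and $D_-\psi=-S-q_1$. By (2.2),
$$D_-p_1=-C(p_1-S)+(k-C)(p_1+S)=(k-2C)p_1+kS.$$
The identity $D_-p_{j+1}=D_+D_-p_j+(k-C)(p_{j+1}-D_-p_j)$ then gives the first equation by induction. The second is obtained in the same way. The last assertion follows inductively from (2.1) and (2.3), because $r\partial_t$ and $r\partial_r$ are combinations of $D_\pm$ with coefficients smooth in $(a,b)$. ∎

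**Lemma 2.2.** *Prescribe smooth $(a,b)$ on the line $r=1$, with $|a|,|b|\le M$ and all derivatives bounded. Then (2.1) has a smooth solution on $\{t\in\mathbb R,\ r\ge1\}$, and $|a|,|b|\le M$ everywhere.*

*Proof.* This is a diagonal hyperbolic system with evolution variable $r$, so there is a local solution. Write $S=\omega(a-b)$ with $\omega>0$. Then $D_-a=\omega(b-a)$ and $D_+b=\omega(a-b)$.

Let $\mathcal E(\lambda)=\sup_t\max(a-M,b-M,0)$. On any compact interval of existence, integration along rays gives $\mathcal E(\lambda)\le(\sup\omega)\int_0^\lambda\mathcal E$. Hence $\mathcal E=0$. The lower bound is proved in the same way.

By (2.3), $p_1$ and $q_1$ solve linear equations with bounded coefficients along rays. So the gradient is bounded on bounded $r$-intervals, and the solution continues to all $r$. ∎

The next lemma is the monotonicity formula. Write $q=q_1$ and
$$H=\sqrt{m^2+q^2},\qquad g=C-\frac{2m^2}k.$$
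Define a one-form $\Omega$ by $\Omega(D_-)=H$ and $\Omega(D_+)=-g$.

**Lemma 2.3.** *Every smooth solution of (2.1) satisfies*
$$
d\Omega(D_+,D_-)\le0\qquad\text{and}\qquad C+D_-\log C\le H.
$$

*Proof.* By (2.2),
$$E:=d\Omega(D_+,D_-)=D_+H+D_-g+(C-k)(H+g).$$
By Lemma 2.1, $D_+H=\frac qH\big((k-2C)q-kS\big)$. Also $D_-g=-S(S+q)$. Therefore
$$
E=(k-2C)\Big(H-\frac{m^2}H\Big)-qS\Big(1+\frac kH\Big)-C^2+m^2+(C-k)\Big(H+C-\frac{2m^2}k\Big).
$$
Write $q=-m\sinh\chi$. Then $H=m\cosh\chi$ and $-qS=CH-m^2\cosh(\psi-\chi)$. After this substitution the terms without a factor $m^2$ cancel, leaving
$$
\frac{HE}{m^2}=-(k+H)\big(\cosh(\psi-\chi)-1\big)+\frac2k(C-k)(k-H). \tag{2.4}
$$
Since $|\log(C/H)|\le|\psi-\chi|$,
$$\cosh(\psi-\chi)-1\ge\frac{(C-H)^2}{2CH}.$$
The two numbers $H(C-k)$ and $C(k-H)$ have sum $k(C-H)$, so
$$4CH(C-k)(k-H)\le k^2(C-H)^2.$$
Thus the right side of (2.4) is at most $-(C-H)^2/(2C)\le0$.

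Finally, $C+D_-\log C=(m^2-qS)/C$, which is at most $H$ by Cauchy–Schwarz. ∎

## 3. A discretely self-similar core

Until the end of Section 5 the singular time is $t=0$. Fix an integer $N\ge2$ and put $\nu=m/(4N)$. Let
$$\Theta(z)=\theta_0\tanh(L\sin z),\qquad0<\theta_0<\sqrt d .$$
Since $k=\sqrt{m^2+d}$, we can fix $\theta_0$ close to $\sqrt d$ and $L$ large so that
$$
\frac1{2\pi}\int_0^{2\pi}\Big(k-\sqrt{m^2+\Theta(z)^2}\Big)dz<\nu. \tag{3.1}
$$
Define $\gamma>0$ by $2\gamma=k-\sqrt{m^2+\theta_0^2}$. The function $\Theta$ is analytic and has mean zero. So $h(z)=\int_0^z\Theta$ is analytic, periodic and nonconstant.

**Proposition 3.1.** *Let $\delta\in(0,1)$. There exist $\Lambda>1$, a smooth curve $\Gamma=\{t=t_\Gamma(r),\ r>0\}$ with $t_\Gamma<0$, a smooth solution of (2.1) on the core*
$$\mathcal C=\{r>0,\ t\le t_\Gamma(r)\},$$
*and a smooth function $\psi_*$ on $\Gamma$. All are invariant under $(t,r)\mapsto(\Lambda t,\Lambda r)$, and they have the following properties.*

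**(a)** *The flow $(\rho,u)$ extends analytically across $\{x=0,\ t<0\}$, and $\rho(t,0)$ is not constant.*

**(b)** *On $\Gamma$, both $D_\pm$ point strictly out of $\mathcal C$. The tangent field $V$ of $\Gamma$ normalized by $V\lambda=1$ is*
$$V=(1+\mu)D_--\mu D_+,\qquad0<\mu\le\delta.$$

**(c)** *With $S_*=m\sinh\psi_*$, we have on $\Gamma$*
$$|S_*|\le\theta_0,\qquad|\psi-\psi_*|+|Vb+S_*|+|V\psi_*|\le\delta.$$
*The mean of $k-m\cosh\psi_*$ over one period in $\lambda$ is less than $\nu$.*

*Proof.* For a small $\varepsilon>0$, introduce coordinates $(\sigma,y)$ on $\{t<0\}$ by
$$
t=-\int_\sigma^\infty e^{-\sigma'-h(\varepsilon\sigma')/\varepsilon}\,d\sigma',\qquad r=e^{-\sigma}y.
$$
Put $z=\varepsilon\sigma$. The shift $\sigma\mapsto\sigma-2\pi/\varepsilon$ is the dilation by $\Lambda=e^{2\pi/\varepsilon}$. We seek
$$a=\varepsilon^{-1}h(z)+\alpha(z,y),\qquad b=\varepsilon^{-1}h(z)+\beta(z,y),$$
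where $\alpha,\beta$ are $2\pi$-periodic in $z$ and vanish at $y=0$.

With $P=ye^{-\alpha}$ and $Q=ye^{-\beta}$,
$$
D_+=(1+P)y\partial_y+P\partial_\sigma,\qquad D_-=(1-Q)y\partial_y-Q\partial_\sigma. \tag{3.2}
$$
Since $\psi=\alpha-\beta$, system (2.1) becomes
$$
(1-Q)\,y\alpha_y=Q(\Theta+\varepsilon\alpha_z)-S,\qquad(1+P)\,y\beta_y=S-P(\Theta+\varepsilon\beta_z). \tag{3.3}
$$
This system also makes sense at $\varepsilon=0$.

*Step 1: the axis.* Substitute $(\alpha,\beta)=y\big(d^{-1}(\Theta,-\Theta)+W\big)$. Then (3.3) takes the form
$$
yW_y+(I+J)W=y\,\Phi(y,z,\varepsilon,W,W_z),\qquad J=m\begin{pmatrix}1&-1\\-1&1\end{pmatrix},
$$
with $\Phi$ analytic near $y=0$. It has a unique formal solution $W=\sum_{j\ge1}W_j(z,\varepsilon)y^j$, because $((j+1)I+J)W_j$ is the coefficient of $y^{j-1}$ in $\Phi$.

Since $J\ge0$, the entries of $((j+1)I+J)^{-1}$ are at most $1/j$ in absolute value. Hence, near $(y,z,\varepsilon)=(0,z_0,0)$, the formal solution is majorized by the solution of
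$$\widehat W_y=\widehat\Phi(y,z-z_0,\varepsilon,\widehat W,\widehat W_z),\qquad\widehat W|_{y=0}=0.$$
Here each component of $\widehat\Phi$ is the sum of convergent majorants of the two components of $\Phi$. By the Cauchy–Kovalevskaya theorem, the series converges.

By compactness in $z_0$ and uniqueness of the series, we obtain a periodic solution of (3.3) that is analytic in $(y,z,\varepsilon)$ for small $|y|$ and $|\varepsilon|$.

The map $(\alpha,\beta)(z,y)\mapsto(\beta,\alpha)(z,-y)$ preserves (3.3). By uniqueness, $\beta(z,y)=\alpha(z,-y)$. So $c$ is even in $r$ and $v$ is odd, and $(\rho,u)$ is analytic in $(t,x)$ near the axis. There $\rho=e^{-h(z)/\varepsilon}$. This proves (a).

*Step 2: the case $\varepsilon=0$.* For each $z$, (3.3) is now an ODE with parameter $\theta=\Theta(z)$, where $|\theta|<\theta_0$. While $y>0$ and $Q<1$, set
$$\kappa=\frac{1-Q}{1+P}\in(0,1).$$
From (3.3) and $Q=Pe^\psi$,
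$$
y\kappa_y=-\frac{P+Q-S(Q-P)}{(1+P)^2}=-\frac{(P+Q)(k-C)}{(1+P)^2}.
$$
Let a prime denote $(1-Q)y\partial_y$. Using $Q+\kappa P=1-\kappa$, we obtain the planar system
$$
\kappa'=-\kappa(1-\kappa)(k-C),\qquad\psi'=\theta(1-\kappa)-S(1+\kappa). \tag{3.4}
$$
Near $y=0$ we have $|S|<\theta_0$, and the second equation preserves this inequality. Therefore $2\gamma\le k-C\le1$, and $\kappa$ is strictly decreasing.

We also have
$$P=\frac{1-\kappa}{\kappa+e^\psi},\qquad(\log y)'=1-Q=\kappa(1+P)\in(0,1).$$
These formulas show that the solution of (3.3) continues as long as $\kappa$ is bounded away from zero. So for any $\eta\in(0,1/2)$, $\kappa$ reaches $\eta$ at a unique finite point $y=Y(z)$. Since $\kappa'<0$, the function $Y$ is smooth and periodic.

Put $\psi_*(z)=\operatorname{arsinh}(\Theta(z)/m)$. Then
$$(\psi-\psi_*)'=-m(\sinh\psi-\sinh\psi_*)-\kappa(\theta+S).$$
Because $|\kappa'|\le\kappa$, it takes time at least $\frac12\log(1/\eta)$ for $\kappa$ to fall from $\sqrt\eta$ to $\eta$. Consequently, uniformly in $z$,
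$$
|\psi-\psi_*|=O(\eta^{m/2}+\eta^{1/2})\qquad\text{at }y=Y(z).
$$
Fix $\eta$ so small that this quantity and $\eta/(1-\eta)$ are both less than $\delta/2$.

*Step 3: small $\varepsilon>0$.* Use $\bar y=y/Y(z)$ as the evolution variable, on an interval $[\bar y_0,1]$ whose left end lies in the region of Step 1. Then (3.3) is a diagonal hyperbolic system on the circle $z\in\mathbb R/2\pi\mathbb Z$.

Near the solution of Step 2, the coefficients of the $\bar y$-derivatives are bounded away from zero. The system and its data depend smoothly on $\varepsilon$. By continuous dependence, for small $\varepsilon$ the solution exists on all of $0\le y\le Y(z)$, and it converges there in $C^1$ to the solution of Step 2 as $\varepsilon\to0$.

Let $\Gamma=\{y=Y(\varepsilon\sigma)\}$. On $\Gamma$ we have $d\lambda/d\sigma=-1+O(\varepsilon)$. Thus $\Gamma$ is a graph $t=t_\Gamma(r)$, and $\mathcal C=\{0<y\le Y\}$. By (3.2), $D_\pm\log(y/Y)>0$ on $\Gamma$ for small $\varepsilon$.

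In the frame $(\partial_\sigma,y\partial_y)$ we have $V=-\partial_\sigma+O(\varepsilon)$. Since $V\lambda=D_\pm\lambda=1$, we can write $V=(1+\mu)D_--\mu D_+$. Comparing the $y\partial_y$ components gives
$$\mu=\frac{1-Q}{P+Q}+O(\varepsilon)\longrightarrow\frac\eta{1-\eta}.$$
This proves (b) for small $\varepsilon$.

Finally, $Vb=-\Theta+O(\varepsilon)$ and $V\psi_*=O(\varepsilon)$, and the mean in (c) converges to the left side of (3.1). This proves (c). ∎

## 4. The exterior of the core

Take the solution of Proposition 3.1. The number $\delta$ will be chosen small depending only on $d$, $\theta_0$ and $\nu$. Implicit constants in $O(\delta)$ depend only on $d$ and $\theta_0$. Constants denoted by $K$ may depend on the whole solution, but never on the point or ray under consideration.

On the line $r=1$, the core solution gives data for $t\le t_\Gamma(1)$. These data and all their derivatives are bounded, by dilation invariance and regularity at the axis. Extend them smoothly to all $t$, with $a=b=0$ for $t\ge0$.

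Lemma 2.2 gives a smooth solution on $r\ge1$ with $|a|,|b|\le M$. By (b), rays traced from a point of $\mathcal C$ toward smaller $r$ stay in $\mathcal C$. By uniqueness, the new solution therefore agrees with the core solution on $\mathcal C\cap\{r\ge1\}$. In the same way, $a=b=0$ for $t\ge r-1$.

Consider the wedge
$$\mathcal W=\{r\ge1,\ t_\Gamma(r)\le t\le0\}.$$
An in-ray that enters $\mathcal W$ stays in it. The key estimate is the following.

**Proposition 4.1.** *If $\delta$ is small enough, every in-ray segment in $\mathcal W$ satisfies*
$$
\int(k-C)\,d\lambda\le2\nu\,\Delta\lambda+K. \tag{4.1}
$$

*Proof.* We have $|t_\Gamma(r)|\le Kr$, and $dt/dr\ge e^{-M}$ on out-rays. So all out-ray segments in $\mathcal W$ have length at most $K$.

Let $\mathcal W'\subset\mathcal W$ be the part swept out by the out-rays issuing from $\Gamma\cap\{r\ge1\}$. The set $\mathcal W\setminus\mathcal W'$ is bounded, so it suffices to work in $\mathcal W'$.

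Label each out-ray by the value $\xi\ge0$ of $\lambda$ at its starting point on $\Gamma$, and put $w=\lambda-\xi$. Then $(w,\xi)$ are coordinates on $\mathcal W'$, with
$$0\le w\le K,\qquad D_+=\partial_w,\qquad\Gamma=\{w=0\}.$$
By (2.2), $D_+(D_-\xi)=(k-C)D_-\xi$. By (b), $D_-\xi=1/(1+\mu)$ on $\Gamma$. Thus $X=1/D_-\xi$ is positive, and
$$
\partial_wX=(C-k)X,\qquad X|_{w=0}=1+\mu,\qquad\partial_wb=S. \tag{4.2}
$$
In-rays stay in $\mathcal W'$. Parametrized by $\xi$, they satisfy
$$
\frac{dw}{d\xi}=X-1,\qquad\frac{da}{d\xi}=-XS,\qquad d\lambda=X\,d\xi. \tag{4.3}
$$
Along any in-ray segment, $|\Delta\lambda-\Delta\xi|\le K$. We regard $\psi_*$, $S_*$ and $b_\Gamma=b|_\Gamma$ as functions of $\xi$.

*Step 1: a reference ray.* Let $w=w_0(\xi)$ be the in-ray starting at $(0,0)$, and let $\mathcal S=\{0\le w\le w_0(\xi)\}$. Every point of $\mathcal S$ lies on an in-ray that starts on $\Gamma$ and stays in $\mathcal S$. We claim that
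$$
X=1+O(\delta),\qquad\psi=\psi_*(\xi)+O(\delta)\qquad\text{on }\mathcal S. \tag{4.4}
$$

Choose $\delta_0\in(0,1)$, depending only on $d$ and $\theta_0$, such that $|\psi-\psi_*|\le\delta_0$ implies $k-C\ge\gamma$. Suppose $|\psi-\psi_*|\le\delta_0$ on $\mathcal S\cap\{\xi\le\xi_1\}$. On this set, (4.2) gives
$$e^{-w}\le X\le(1+\delta)e^{-\gamma w}.$$
In particular $X<1$ when $w\ge\delta/\gamma$, so $w_0\le\delta/\gamma$ by (4.3). Hence $X=1+O(\delta)$ and $b=b_\Gamma+O(\delta)$.

Put $\zeta=a-b_\Gamma-\psi_*$, so that $\psi=\psi_*+\zeta+O(\delta)$. By (c) and (4.3), along each in-ray,
$$
\frac{d\zeta}{d\xi}=-XS+S_*+O(\delta)=-m\big(\sinh(\psi_*+\zeta)-\sinh\psi_*\big)+O(\delta).
$$
Also $|\zeta|\le\delta$ at the starting point. Since $\sinh$ has slope at least one, $\zeta=O(\delta)$ uniformly in $\xi_1$. For small $\delta$ this improves the assumed bound, and (4.4) follows by continuity in $\xi_1$.

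By (4.4) and the last statement of (c), for small $\delta$ the reference ray satisfies
$$
\int_{\xi_0}^{\xi_1}(k-C)X\,d\xi\le2\nu(\xi_1-\xi_0)+K. \tag{4.5}
$$

*Step 2: all in-rays approach the reference ray.* On $\Gamma$ we have $Vb=(1+\mu)q-\mu S$, so $q=-S_*+O(\delta)$. Therefore, for small $\delta$,
$$
\Omega(V)=(1+\mu)H+\mu g\le\sqrt{m^2+\theta_0^2}+O(\delta)\le k-\gamma.
$$
We now fix $\delta$.

Let $w=w(\xi)$, $\xi_0\le\xi\le\xi_1$, be any in-ray segment in $\mathcal W'$. By Lemma 2.3, $d\Omega$ is a nonpositive multiple of $dw\wedge d\xi$. Apply Stokes' theorem on $\{\xi_0\le\xi\le\xi_1,\ 0\le w\le w(\xi)\}$. The two sides that are out-rays contribute at most $K$, because $g$ and $w$ are bounded. So along the segment,
$$\int H\,d\lambda\le(k-\gamma)(\xi_1-\xi_0)+K.$$
The second inequality of Lemma 2.3 and the boundedness of $\log C$ now give
$$
\int(C-k)\,d\lambda\le-\gamma(\xi_1-\xi_0)+K. \tag{4.6}
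$$

By (4.2), the flow of the equation $dw/d\xi=X-1$ has derivative
$$
\frac{\partial w(\xi_1)}{\partial w(\xi_0)}=\exp\int_{\xi_0}^{\xi_1}(C-k)X\,d\xi .
$$
Estimate (4.6) applies to every ray between the given ray and the reference ray. Hence
$$
|w(\xi)-w_0(\xi)|\le Ke^{-\gamma(\xi-\xi_0)}\qquad(\xi\ge\xi_0). \tag{4.7}
$$

*Step 3: comparison with the reference ray.* Let $a_0,b_0,X_0$ denote the values on the reference ray at the same $\xi$. By (4.2), $X$ is bounded above and below by positive constants, and $X$ and $b$ are uniformly Lipschitz in $w$. So (4.7) gives
$$|b-b_0|+|X-X_0|\le Ke^{-\gamma(\xi-\xi_0)}.$$
By (4.3),
$$
\Big|\frac{d(a-a_0)}{d\xi}+mX_0\big(\sinh(a-b_0)-\sinh(a_0-b_0)\big)\Big|\le Ke^{-\gamma(\xi-\xi_0)}.
$$
This equation damps $a-a_0$ at a rate at least $m\inf X_0>0$, and $|a-a_0|\le2M$ initially. Therefore
$$\int_{\xi_0}^\infty\big(|a-a_0|+|b-b_0|+|X-X_0|\big)\,d\xi\le K.$$
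So the integrals of $(k-C)X\,d\xi$ along the two rays differ by at most $K$. Now (4.1) follows from (4.5). ∎

**Proposition 4.2.** *On $\mathcal W$ we have $|\partial_{t,r}^j(a,b)|\le Kr^{-j}$ for $0\le j\le N$.*

*Proof.* By Lemma 2.1, it suffices to bound $p_j$ and $q_j$ for $j\le N$. They are bounded on $\Gamma$ by dilation invariance, and on the segment $\{r=1,\ t_\Gamma(1)\le t\le1\}$ by compactness.

Every out-ray in $\mathcal W$ starts on one of these two sets and has bounded length. The triangular system (2.3) therefore bounds all the $q_j$.

Next we bound the $p_j$ on $\{t=0\}$. Trace the in-ray through $(0,r)$ toward smaller radii $r'$. Along it, $t\ge e^{-M}(r-r')$. Within length $\log(1+e^M)$ it reaches either the segment above or the region $\{t\ge r'\}$, where all $p_j$ vanish. So (2.3) bounds the $p_j$ on $\{t=0\}$.

Thus the $p_j$ are bounded wherever an in-ray enters $\mathcal W$. Inside $\mathcal W$, Proposition 4.1 and $C\ge m$ give, on every in-ray segment and for $1\le j\le N$,
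$$
\int\big(j(k-C)-C\big)\,d\lambda\le(2N\nu-m)\Delta\lambda+K=-\frac m2\Delta\lambda+K.
$$
If $p_1,\dots,p_{j-1}$ are bounded, then so is $F_j$, and variation of constants in (2.3) bounds $p_j$. Induction on $j$ finishes the proof. ∎

## 5. Proof of Theorem 1

Choose an integer $n\ge s+1$, and carry out Sections 3 and 4 with $N=n+1$.

**Passing to the limit.** Proposition 4.2, together with the dilation invariance of the core and its regularity at the axis, gives
$$|\partial^j_{t,r}(a,b)|\le K(r+|t|)^{-j}\qquad(t\le0,\ r\ge1,\ 0\le j\le N).$$
The rescaled solutions $(a,b)(\Lambda^\ell t,\Lambda^\ell r)$, $\ell\in\mathbb N$, satisfy the same bounds on $\{t\le0,\ r\ge\Lambda^{-\ell}\}$. They all agree with the core solution in $\mathcal C$. By Arzelà–Ascoli, a subsequence converges in $C^n$ on compact subsets of $\{t\le0,\ r>0\}$.

Together with Proposition 3.1(a), the limit defines a radial solution $U=(c,u)$ of (1.2) with
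$$
U\in C^n\big(((-\infty,0]\times\mathbb R^d)\setminus\{(0,0)\}\big),\qquad|\nabla U|\le\frac K{|t|+|x|}. \tag{5.1}
$$
Since $a$ and $b$ are bounded, the values of $U$ lie in a compact subset of the open convex cone $\mathcal O=\{|u|<c\}$. The central density is analytic, nonconstant and periodic in $\log|t|$.

**The lower bound.** Choose $r_0>0$ such that the cone $\{0<r\le r_0|t|,\ t<0\}$ lies in the core. The function
$$t\mapsto|t|\max_{|x|\le r_0|t|}|\nabla U(t,x)|$$
is continuous and periodic in $\log|t|$. If it vanished at some $t_0$, local uniqueness would make $U$ constant near $(t_0,0)$. This is impossible, since $\rho(t,0)$ is analytic and nonconstant. Hence this function has a positive lower bound.

**Localization.** Let $\chi$ be a smooth radial cutoff with $0\le\chi\le1$, equal to $1$ on $\{1\le|x|\le4\}$ and supported in $\{1/2<|x|<5\}$. Put $\bar U=(1,0)$. For $0<T\le1$, prescribe at time $-T$ the data
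$$\bar U+\chi\,\big(U(-T,\cdot)-\bar U\big).$$
By (5.1), these data are bounded in $\bar U+H^n$ uniformly in $T$. By convexity, they take values in a fixed compact subset of $\mathcal O$.

For small $T$, the local theory gives a solution $\widetilde U$ on $[-T,0]$, with bounds independent of $T$ and values in a compact subset of $\mathcal O$. It is radial by uniqueness. For small $T$, finite propagation speed gives $\widetilde U=U$ on $\{2\le|x|\le3\}$ and $\widetilde U=\bar U$ on $\{|x|\ge6\}$.

Use $U$ on $\{|x|\le3\}$ and $\widetilde U$ on $\{|x|\ge2\}$. The result solves (1.2), and its difference from $\bar U$ belongs to
$$C([-T,0);H^n)\cap C^1([-T,0);H^{n-1}).$$
Since $c$ is bounded above and below, the regularity and the gradient bounds pass to $\rho=1/c$. Translating time by $T$ gives all the assertions of Theorem 1. ∎

## 6. Proof of Theorem 2

On $\{t\le0\}\setminus\{(0,0)\}$, write $x+it=Re^{i\vartheta}$ with $-\pi\le\vartheta\le0$. Define
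$$\Psi=(\Psi^1,\Psi^2)=\big(R^{1+i}e^{i\vartheta},\,R\big)\in\mathbb C\times\mathbb R=\mathbb R^3,$$
and
$$
U=\Psi_x=\big(R^i(1+ie^{i\vartheta}\cos\vartheta),\ \cos\vartheta\big).
$$
Both $\Psi_x$ and $\Psi_t$ are analytic functions on the compact cylinder with coordinates $(\log R\bmod2\pi,\ \vartheta)$.

**$U$ embeds this cylinder.** The squared modulus of its first component is
$$(\sin\vartheta-\cos\vartheta)^2+\cos^2\vartheta>0.$$
The last component of $U$ determines $\vartheta$, and the first then determines $\log R\bmod2\pi$. The derivative in $\log R$ is a nonzero rotation of the first component. The derivative in $\vartheta$ changes the last component, except at $\vartheta=0,-\pi$, where the displayed modulus has nonzero derivative.

So $U$ is an injective immersion. It extends to an embedding of a slightly longer open cylinder, whose image we call $\Sigma$.

**The vectors $e_0=\Psi_{xx}$, $e_1=-\Psi_{xt}$, $e_2=\Psi_{tt}$ form a basis of $\mathbb R^3$.** It suffices to check independence of the three entries of the Hessian of $\Psi$ in the orthonormal polar frame. The radial and mixed entries are
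$$\big(i(1+i)R^{-2}\Psi^1,\ 0\big)\qquad\text{and}\qquad\big(-R^{-2}\Psi^1,\ 0\big).$$
They span $\mathbb C\times\{0\}$ over $\mathbb R$. The angular entry has last component $1/R\neq0$.

**The flux.** Define $f$ on $\Sigma$ by $f(\Psi_x)=-\Psi_t$. The vectors $e_0,e_1$ span the tangent plane of $\Sigma$, and any extension of $f$ satisfies
$$Df\,e_0=e_1,\qquad Df\,e_1=e_2\qquad\text{on }\Sigma.$$
If the transversal derivative is $Df\,e_2=n_0e_0+n_1e_1+n_2e_2$, then the characteristic polynomial of $Df$ is $\omega^3-n_2\omega^2-n_1\omega-n_0$.

Now consider the requirement
$$
\det(\omega I-Df)=\omega^3-\omega\qquad\text{for all }\omega. \tag{6.1}
$$
This is a system of three analytic first-order equations for the three components of $f$. On $\Sigma$ it holds exactly when $Df\,e_2=e_1$. Moreover, the coefficients of the characteristic polynomial are an invertible affine function of the transversal derivative there.

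By the implicit function theorem, (6.1) can therefore be solved locally for the transversal derivative. The Cauchy–Kovalevskaya theorem gives a unique analytic solution near each point of $\Sigma$. By uniqueness these solutions glue to a flux $f$ satisfying (6.1) on a neighborhood $\mathcal G$ of the compact cylinder. The eigenvalues are constant and distinct, so the system is strictly hyperbolic, symmetrizable and totally linearly degenerate.

**The solution.** By construction, $U_t+f(U)_x=\Psi_{xt}-\Psi_{tx}=0$. The range of $U$ is compact. Its last component is $x/\sqrt{x^2+t^2}$, so $|U_x(t,0)|\ge1/|t|$.

It remains to localize. Choose a smooth curve $\Xi:\mathbb R\to\{t\le0\}\setminus\{(0,0)\}$ with $\Xi(x)=(0,x)$ for $1\le|x|\le4$ and $\Xi(x)=(-1,0)$ for large $|x|$. At time $-T$, prescribe the data $U(\Xi(x)-(T,0))$. They take values in the compact cylinder, are constant for large $|x|$, and have all derivatives bounded uniformly in $T\in(0,1]$.

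For small $T$, the corresponding solution is smooth on $[-T,0]$, stays in a compact subset of $\mathcal G$, and equals $U$ for $2\le|x|\le3$. Glue it to $U$ as in Section 5 and translate time by $T$. ∎
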